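\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\str}[1]{\mathbf{#1}}
\newcommand{\K}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\st}{st}
\newcommand{\Forb}{\mathrm{Forb}_{\mathrm h}}
\newcommand{\Fraisse}{Fra\"{\i}ss\'e}

\title{Big Ramsey degrees using insertion spaces}
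\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hubi\v cka proved that the universal homogeneous partial order has finite big Ramsey degrees. We extend this to every structure in a finite relational language, of any arity, whose obstacles to completion are finitely many skeleta of simplices and a regular family of cycles. All these structures admit big Ramsey structures.

Matching lower bounds give two classifications. We characterise the free amalgamation classes in finite relational languages that have finite big Ramsey degrees, and we do the same for classes given by forbidding homomorphisms from finitely many connected structures. For example, the generic tetrahedron-free $3$-uniform hypergraph has finite big Ramsey degrees, while the generic $3$-uniform hypergraph with no three edges on four vertices does not.
\end{abstract}

\section{Introduction}
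All structures in this paper are countable and, apart from expansions, have a finite relational language. Let $\Emb(\str A,\str M)$ be the set of embeddings of $\str A$ into $\str M$. The \emph{big Ramsey degree} of a finite substructure $\str A$ of an infinite structure $\str M$ is the least $\ell\le\omega$ such that every finite colouring of $\Emb(\str A,\str M)$ takes at most $\ell$ values inside some copy of $\str M$~\cite{KPT}. If it is finite for all $\str A$, then $\str M$ has \emph{finite big Ramsey degrees}. An expansion $\str M^*$ of $\str M$ colours each $f\in\Emb(\str A,\str M)$ by the pullback of $\str M^*$ along $f$. It is a \emph{big Ramsey structure}~\cite{ZuckerDyn} if, for every $\str A$, the number of these colours is finite and equals the big Ramsey degree, and each of them occurs in every copy of $\str M$.

Hubi\v cka~\cite{Hub} proved that the universal homogeneous partial order $\str P$ has finite big Ramsey degrees. A feature of $\str P$ is that an order specified on some pairs can be completed unless it contains a bad cycle. More generally, a \emph{partial structure} is specified only on the faces of a simplicial complex. It is a \emph{skeleton} if its faces are all the sets of at most $s$ vertices, for some $s\ge2$. (Section~\ref{sec:prelim} has the full definitions.) Our first result is the following.

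\begin{theorem}\label{thm:main}
Let $\str M$ be an infinite structure. Suppose that there are a finite family $\cS$ of skeleta and a regular language $\cW$ such that a partial structure is realisable in $\str M$ if and only if it contains no member of $\cS$ and no closed walk whose word is in $\cW$. Then $\str M$ has finite big Ramsey degrees and admits a big Ramsey structure.
\end{theorem}

Hubi\v cka's theorem is a case with $\cS=\emptyset$. The next two theorems show that skeleta and cycles are the right shapes.

Two structures \emph{agree outside the star of $T$} if, on their common vertices, their relations differ only in tuples whose vertex set properly contains $T$. A class $\K$ has the \emph{link extension property} if the following holds whenever $\str D\in\K$, $y\in D$ and $\emptyset\ne T\subseteq D\setminus\{y\}$:
\begin{quote}
Every $\str D'\in\K$ on $D\setminus\{y\}$ which agrees with $\str D$ outside the star of $T$ extends to some $\str D''\in\K$ on $D$ which agrees with $\str D$ outside the star of $T$.
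\end{quote}
The \emph{age} of a tuple over a finite set records which finite configurations can be assembled from the types of its subtuples (Definition~\ref{def:age}).

\begin{theorem}\label{thm:free}
Let $\str M$ be the \Fraisse{} limit of a free amalgamation class $\K$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\str M$ has finite big Ramsey degrees.
\item $\str M$ admits a big Ramsey structure.
\item $\K$ has the link extension property, and for every $k$ there are only finitely many ages of $k$-tuples in $\str M$.
\end{enumerate}
If $\K$ is defined by finitely many forbidden substructures, these conditions are equivalent to the link extension property alone.
\end{theorem}

Let $\Forb(\cF)$ be the class of structures that receive no homomorphism from a member of $\cF$. If $\cF$ is a finite family of finite connected structures, this class has a \emph{universal} member, into which all members embed~\cite{CSS}. Without changing the class we may assume that $\cF$ is \emph{reduced}: its members are cores (all their endomorphisms are automorphisms) and no member maps homomorphically to another. The \emph{complex of a structure} is generated by its vertices and the vertex sets of its tuples. A complex is \emph{tame} if it is built from skeleta and cycles by repeatedly gluing two complexes along a face.

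\begin{theorem}\label{thm:hom}
Let $\cF$ be a reduced finite family of finite connected structures and let $\str M$ be an infinite universal member of $\Forb(\cF)$. Then $\str M$ has finite big Ramsey degrees if and only if the complex of every member of $\cF$ is tame, and in that case $\str M$ admits a big Ramsey structure. The same holds within graphs and within uniform hypergraphs.
\end{theorem}

\begin{corollary}\label{cor:hyper}
Let $\str F$ be a finite $r$-uniform hypergraph, $r\ge 2$, with at least one edge, in which any two vertices lie in a common edge. The generic $r$-uniform hypergraph with no copy of $\str F$ has finite big Ramsey degrees if and only if $\str F$ is complete. This holds both when induced copies are forbidden and when all copies are.
\end{corollary}

The subject began with the work of Laver and Devlin on the rationals~\cite{Devlin}. Forbidden cliques were first handled by Dobrinen~\cite{Dob1,Dob2}. Zucker~\cite{Zucker} then treated all finitely constrained free amalgamation classes in binary languages, which is the binary case of Theorem~\ref{thm:main} with $\cW=\emptyset$. The method of~\cite{Hub} was extended to binary structures with forbidden cycles in~\cite{Cycles}. Exact degrees and big Ramsey structures are known for $\str P$~\cite{Poset} and for Zucker's classes~\cite{Exact}.

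In higher arities, finiteness was known for unrestricted structures and for forbidden structures covered by a single tuple~\cite{Hyper,InfLang}. Aranda et al.~\cite{Types} found an obstacle to going further and conjectured that a certain ternary class has infinite degrees; we confirm this in Section~\ref{sec:app}. See also~\cite{HK} for open questions about hypergraphs. Sauer~\cite{Sauer} showed that infinitely many ages can force an infinite degree. Hu~\cite{Hu} recently used Sauer's argument to construct a finitely constrained ternary free amalgamation class with an infinite vertex degree, and also obtained big Ramsey structures for unrestricted structures. Problem~6.3.3 of~\cite{Exact} asks about all finitely constrained free amalgamation classes. Theorem~\ref{thm:free} decides, for each of them, both finiteness and the existence of a big Ramsey structure. We do not compute exact degrees.

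Several ideas are borrowed. Our Ramsey theorem follows the combinatorial forcing scheme of~\cite{CS,Kar}, as adapted to trees with a successor operation in~\cite{Succ}. Our types of sets are close to the weak types of~\cite{Types}. Auxiliary vertices were used to bound envelopes in~\cite{Zucker,InfLang}, and cycles are excluded as in~\cite{Hub,Cycles}. The colouring in Proposition~\ref{prop:block} is inspired by the colourings of $\omega$-edge-labelled hypergraphs in~\cite{HKTZ}.

Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:ins} proves a Ramsey theorem for insertions, which replace the parameter words of~\cite{Hub}, and Section~\ref{sec:env} bounds envelopes. The main theorems are proved in Section~\ref{sec:big}. Applications are in Section~\ref{sec:app}, and Section~\ref{sec:concl} has some remarks.

\section{Preliminaries}\label{sec:prelim}
Fix a finite relational language $L$ and an integer $r\ge2$ bounding its arities. The vertex set of $\str A$ is $A$. Intervals are intervals of integers.

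\subsection{Partial structures}
A \emph{complex} on a set is a family of nonempty finite subsets, the \emph{faces}, which contains all singletons and is closed under nonempty subsets. Two vertices are \emph{adjacent} if they form a face. Cliques and connectivity refer to this graph. For $s\ge2$, an \emph{$s$-skeleton} is a nonempty finite complex whose faces are all nonempty sets of at most $s$ vertices. A \emph{cycle} is the complex of vertices and edges of a graph cycle.

A \emph{partial structure} $\str C$ is a complex with faces of size at most $r$, together with an $L$-structure on every face, these being compatible with restriction. We write $\str C[Y]$ for the partial structure induced on $Y$. An \emph{embedding} into $\str C$ is an isomorphism onto some $\str C[Y]$. A \emph{realisation} of $\str B$ in $\str C$ is an injection that maps every face isomorphically onto a face. If one exists, we also say that $\str C$ \emph{contains} $\str B$. An $L$-structure is viewed as a \emph{complete} partial structure, in which all nonempty sets of size at most $r$ are faces. Two tuples have the \emph{same type over $Y$} if the identity on $Y$ and the coordinatewise map together form an isomorphism of the induced partial structures.

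Throughout, $\cS$ is a possibly infinite family of partial structures on skeleta. A partial structure is \emph{$\cS$-free} if it contains no member of $\cS$.

If $\{u,v\}$ is a face, possibly with $u=v$, the \emph{step} $\st(u,v)$ is the isomorphism type of this face with the pair $(u,v)$ distinguished. Steps form a finite alphabet. A \emph{walk} is a sequence $v_0,\dots,v_\ell$ in which every $\{v_i,v_{i+1}\}$ is a face, and its \emph{word} is the sequence of its steps. It is \emph{closed} if $\ell\ge1$ and $v_\ell=v_0$. A partial structure is \emph{$\cW$-free} if no closed walk has its word in $\cW$.

\subsection{Ranks and ages}
A \emph{$k$-test} is a pair $(\str B,\theta)$, where $\str B$ is a finite partial $L$-structure and $\theta$ is a set of injective partial maps from $B$ to $[0,k)$.

\begin{definition}
Let $\str C$ be $\cS$-free, let $Y\subseteq C$ be finite, and let $\bar v$ be a $k$-tuple of distinct vertices outside $Y$. We say that $\bar v$ \emph{passes} $(\str B,\theta)$ \emph{over $Y$} if there is an $\cS$-free \emph{witness} $\str H$ on the disjoint union of $Y$ and $B$ such that
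\begin{enumerate}
\item $\str H[Y]=\str C[Y]$ and $\str H[B]=\str B$, and
\item for each $f\in\theta$, the identity on $Y$ and the map $b\mapsto v_{f(b)}$ together embed $\str H[Y\cup\operatorname{dom}f]$ into $\str C$.
\end{enumerate}
The \emph{rank} $\rk_{\str C}(\bar v/Y)$ is the set of tests passed. We say that $\str C$ has \emph{finitely many ranks} if, for each $k$, its $k$-tuples have only finitely many ranks over finite sets.
\end{definition}

The rank depends only on the isomorphism type of $(\str C[Y\cup\bar v],\bar v)$, and it can only shrink as $Y$ grows.

\begin{lemma}\label{lem:rank}
The rank $\rk_{\str C}(\bar v/Y)$ is the intersection of the ranks $\rk_{\str C}(\bar v/Y')$ over all cliques $Y'\subseteq Y$, including $\emptyset$. If $\cS$ is finite, every $\cS$-free partial structure has finitely many ranks.
\end{lemma}
\begin{proof}
Suppose that $(\str B,\theta)$ is passed over every clique. The definition prescribes partial structures on $Y$, on $B$ and on each $Y\cup\operatorname{dom}f$. A prescribed face meets $Y$ in a clique of size at most $r$, and the witness over this clique shows that all prescriptions agree on that face. Let $\str H$ consist of the prescribed faces. A member of $\cS$ contained in $\str H$ would meet $Y$ in a clique $Y'$ and would be contained in the witness over $Y'$. So $\str H$ is a witness over $Y$.

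If $\cS$ is finite, this argument uses only cliques $Y'$ of bounded size, and there are finitely many ranks of $k$-tuples over such sets.
\end{proof}

\begin{definition}\label{def:age}
Let $\str M$ be a homogeneous structure and let $Y,\bar v$ be as above. The \emph{age of $\bar v$ over $Y$} is the set of tests $(\str B,\theta)$, with $\str B$ complete, for which there is an embedding $g\colon\str B\to\str M[M\setminus Y]$ such that, for each $f\in\theta$, the tuples $(g(b))_{b\in\operatorname{dom}f}$ and $(v_{f(b)})_{b\in\operatorname{dom}f}$ have the same type over $Y$.
\end{definition}

\begin{observation}\label{obs:age}
Suppose that $\str M$ is homogeneous and that a finite partial structure is realisable in $\str M$ exactly when it is $\cS$-free. Then ranks and ages in $\str M$ determine each other.
\end{observation}
\begin{proof}
By homogeneity a witness can be realised in $\str M$ with $Y$ fixed. So the age consists of the tests in the rank with $\str B$ complete. Conversely, $(\str B,\theta)$ is in the rank exactly when $\str B$ is complete on each $\operatorname{dom}f$ and $(\str B',\theta)$ is in the age for some completion $\str B'$ of $\str B$.
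\end{proof}

\subsection{Two classical theorems}
We use the following special case of the Carlson--Simpson theorem~\cite{CS}; see also~\cite[Theorem~3]{Hub}.

\begin{theorem}\label{thm:CS}
For every finite colouring of the finite words over a finite alphabet $\Gamma$ there is a word $\xi$ over $\Gamma\cup\{\lambda\}$, containing $\lambda$, such that the following words have the same colour: the part of $\xi$ before the first $\lambda$, and every word $\xi(a)$ obtained by replacing all occurrences of $\lambda$ by a letter $a\in\Gamma$.
\end{theorem}

\begin{theorem}[Ne\v set\v ril--R\"odl~\cite{NR}; see also~\cite{HN}]\label{thm:NR}
Let $\str A$ and $\str B$ be linearly ordered members of a free amalgamation class and let $k\ge1$. There is a linearly ordered member $\str C$ such that every $k$-colouring of the ordered copies of $\str A$ in $\str C$ is constant inside some ordered copy of $\str B$.
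\end{theorem}

\section{Insertion spaces}\label{sec:ins}
Fix $\cS$ and a finite nonempty alphabet $\Sigma$. Add to $L$ a unary symbol, and call the vertices satisfying it \emph{starred}. Members of $\cS$ have no starred vertices. A \emph{node of level $n$} is a pair $(\str C,w)$, where the \emph{frame} $\str C$ is an $\cS$-free partial structure on $[0,n]$ in the extended language and $w=w_0\dots w_n$ is a word over $\Sigma$. Let $\cN$ be the set of nodes. Each level is finite.

A vertex $v$ is \emph{open at $m$} if it has a neighbour $u$ with $m\le u<v$. A set is open at $m$ if all its vertices are. For $T\subseteq C\setminus[0,m)$, let $\tp_{\str C}(T/m)$ be the isomorphism type of the ordered partial structure induced on $[0,m)\cup T$. When vertices are added or deleted we renumber, but we keep the names of old vertices and sets.

\subsection{Insertions}
\begin{definition}
An \emph{insertion at $m\ge1$} is a map $e\colon\cN\to\cN$ which fixes the nodes of level less than $m$ and sends every other node $(\str C,w)$ to a node $(e(\str C),e(w))$ such that:
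\begin{enumerate}[label=(I\arabic*)]
\item $e(\str C)$ arises from $\str C$ by adding a new vertex between $m-1$ and $m$, and some faces containing it.
\item All later neighbours of the new vertex are open at $m$ in $\str C$. For every $T$ open at $m$, the type $\tp_{e(\str C)}(T/m+1)$ depends only on $\tp_{\str C}(T/m)$.
\item $e(w)$ arises from $w$ by inserting at position $m$ a copy of $w_{j(e)}$, where $j(e)<m$ depends only on $e$.
\end{enumerate}
The set of insertions at $m$ is denoted by $E_m$.
\end{definition}

The set $E_m$ is finite because faces have at most $r$ vertices. By (I2), insertions commute with taking initial parts of frames, and they do not change the last earlier neighbour of any old vertex. So if $e\in E_n$ and $n\le m$, a set $T$ is open at $m$ in $\str C$ exactly when it is open at $m+1$ in $e(\str C)$. For such $T$,
\begin{equation}\label{eq:type}
\tp_{e(\str C)}(T/m+1)\text{ is determined by }\tp_{\str C}(T/m).
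\end{equation}
To see this, apply (I2) to $T$ together with the vertices of $[n,m)$ that are open at $n$.

A \emph{rule at $m$} is a partial function $\rho$ from types over $m$ to types over $m+1$ which adds a vertex at position $m$, has a domain closed under passing to subsets of $T$, and commutes with this operation. Define $\rho(\str C)$ by adding a new vertex at position $m$, with exactly the faces that $\rho$ prescribes for the open sets whose types are in its domain. If even $\tp_{\str C}(\emptyset/m)$ is outside the domain, the new vertex is isolated, starred and in no other relation. Then (I1) and (I2) hold. Thus a rule and an index $j<m$ define an insertion, provided that every $\rho(\str C)$ is $\cS$-free. The shape of the members of $\cS$ enters through the next observation.

\begin{observation}\label{obs:skel}
Let $\str C$ be $\cS$-free, and suppose that $\rho(\str C)$ contains an $s$-skeleton from $\cS$. Let $B$ be the set of its vertices after the new vertex. Then every $T\subseteq B$ with $|T|<s$ is open at $m$ and has its type in the domain of $\rho$. Every face of the skeleton lies in $B$ or in $[0,m]\cup T$ for such a set $T$.
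\end{observation}
\begin{proof}
The skeleton uses the new vertex. So this vertex is unstarred and forms a face with each such $T$. A face not inside $B$ has fewer than $s$ vertices in $B$.
\end{proof}

\begin{lemma}\label{lem:comm}
If $n\le m$, $e\in E_n$ and $d\in E_m$, then $ed=d'e$ for some $d'\in E_{m+1}$.
\end{lemma}
\begin{proof}
The insertion $d$ changes neither openness at $n$ nor types over $n$. So $ed(\str C)$ is $e(\str C)$ with one more vertex, at position $m+1$, whose later neighbours are open at $m+1$ in $e(\str C)$. Let $T$ be open at $m$ in $\str C$. By (I2) and~\eqref{eq:type}, $\tp_{ed(\str C)}(T/m+2)$ is determined by $\tp_{\str C}(T/m)$, and hence by $\tp_{e(\str C)}(T/m+1)$. This dependence is a rule $\rho$ at $m+1$ with $\rho(e(\str C))=ed(\str C)$.

Suppose that $\str C'$ is a frame and $\rho(\str C')$ contains a member of $\cS$. Delete the vertex $n$ from $\str C'$ to get $\str C$, and let $B$ and $T$ be as in Observation~\ref{obs:skel}. Then $\tp_{\str C'}(T/m+1)=\tp_{e(\str C_0)}(T_0/m+1)$ for some $\str C_0$ and some open set $T_0$. Deleting $n$ gives $\tp_{\str C}(T/m)=\tp_{\str C_0}(T_0/m)$. By~\eqref{eq:type}, $T$ has the same type over $m+1$ in $e(\str C)$ as in $\str C'$. So it has the same type over $m+2$ in $ed(\str C)$ as in $\rho(\str C')$. These two partial structures also agree on $B$. Hence the frame $ed(\str C)$ contains the skeleton, a contradiction.

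Let $d'$ be given by $\rho$, with $j(d')=j(d)$ if $j(d)<n$ and $j(d')=j(d)+1$ otherwise.
\end{proof}

\subsection{Substitutions}
A \emph{substitution} is a finite or infinite product $h=\cdots e_2e_1e_0$, where $e_i\in E_{m_i}$, $m_0<m_1<\cdots$, and infinitely many levels are not among the $m_i$. We say that $h$ \emph{skips} the levels $m_i$, and we let $\tilde h$ enumerate the other levels increasingly. On a node of level $n$ the product stabilises at a node of level $\tilde h(n)$, so $h$ is a map $\cN\to\cN$.

Let $h|n$ be the product of the $e_i$ with $m_i<\tilde h(n)$. It is determined by the map $h$, since its values arise from those of $h$ by deleting the skipped levels above $\tilde h(n)$. It agrees with $h$ on nodes of level at most $n$. Write $g\equiv_nh$ if $g|n=h|n$. Let $\cH$ be the set of substitutions and $\cH_n$ the set of those that skip no level below $n$. The following three facts are immediate.
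\begin{enumerate}[label=(H\arabic*)]
\item For given $n$ and $\tilde h(n)$ there are finitely many possibilities for $h|n$.
\item $h=u\,(h|n)$ for some $u\in\cH_{\tilde h(n)+1}$.
\item If $n_i$ is nondecreasing and unbounded and $h_{i+1}\equiv_{n_i}h_i$ for all $i$, then there is a \emph{limit} $h$ with $h\equiv_{n_i}h_i$ for all $i$.
\end{enumerate}
Lemma~\ref{lem:comm} gives two more.
\begin{enumerate}[label=(H\arabic*),start=4]
\item If $f=f|n$, $n'\ge n$ and $e\in E_{n'}$, then $fe=e'f$ for some $e'\in E_{\tilde f(n')}$.
\item $\cH$ and each $\cH_n$ are closed under composition, and $(gh)|n=(g|\tilde h(n))\,(h|n)$.
\end{enumerate}
For (H4), move $e$ past the factors of $f$ one at a time. The same lemma sorts any finite product of insertions into increasing order without lowering any level. For finite products $g,h$ and $m=\tilde h(n)$, (H2) and (H4) give $gh=u\,(g|m)(h|n)$ with $u\in\cH_{\tilde g(m)+1}$. The product $(g|m)(h|n)$ skips only levels below $\tilde g(m)$. This proves (H5) for finite products, and (H3) extends it to all.

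In particular, $hv\equiv_nh$ whenever $v\in\cH_{n+1}$.

\begin{lemma}\label{lem:fusion}
Let $n\le k$, and let $\Phi(h,f)$ be a statement about $h,f\in\cH_n$ with $f=f|k$. Suppose that for all such $h,f$ there is $v\in\cH_{\tilde f(k)+1}$ such that $\Phi(hvv',f)$ holds for every $v'\in\cH_{\tilde f(k)+1}$. Then some $h\in\cH_n$ satisfies $\Phi(h,f)$ for all such $f$.
\end{lemma}
\begin{proof}
By (H1), list the $f$'s as $f_0,f_1,\dots$ with $\tilde f_i(k)$ nondecreasing. Choose $v_i$ for the pair $(v_0\cdots v_{i-1},f_i)$. By (H3) the product $h=v_0v_1\cdots$ exists, and $h=v_0\cdots v_iv'$ with $v'\in\cH_{\tilde f_i(k)+1}$ for each $i$.
\end{proof}

\subsection{The Ramsey theorem}
Let $n\ge1$. A set $\cA\subseteq\cH_n$ is \emph{large in $\cH_n$} if it is a union of $\equiv_n$-classes and meets $h\cH_n$ for every $h\in\cH_n$. In that case $\{g\in\cH_n:hg\in\cA\}$ is also large for every $h\in\cH_n$.

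\begin{lemma}\label{lem:line}
If $\cA$ is large in $\cH_n$, there is $\ell\in\cA$ with $\ell e\in\cA$ for all $e\in E_n$.
\end{lemma}
\begin{proof}
We first find $m\ge n$ such that for every $u\in\cH_m$ there is $g_u\in\cH_n$ with $\tilde g_u(n)=m$ and $ug_u\in\cA$. Suppose instead that every $m\ge n$ has a counterexample $u_m$. Put $h_{n-1}=\mathrm{id}$, and $h_j=u_{m}h_{j-1}$ with $m=\tilde h_{j-1}(j)$ for $j\ge n$. Then $h_{j+1}\equiv_jh_j$; let $h$ be the limit. If $g\in\cH_n$ and $\tilde g(n)=j$, then $hg\equiv_nu_m(h_{j-1}g)\notin\cA$. This contradicts largeness. So $m$ exists. We may take $g_u=g_u|n$, which leaves finitely many values of $g_u$.

We need two kinds of insertions at a level $p$. Let $O$ denote the set of vertices of $\str C$ open at $p$.
\begin{itemize}
\item For $e\in E_n$ and $p\ge n$, the new vertex of $e^{[p]}(\str C)$ has no neighbour in $[n,p)$ and is attached to $[0,n)\cup O$ just as the new vertex of $e(\str C)$ is. We put $j(e^{[p]})=j(e)$.
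\item For $q<p$, the new vertex of $\delta^{q,p}(\str C)$ has no neighbour in $[q,p)$ and is attached to $[0,q)\cup O$ just as the vertex $q$ is. We put $j(\delta^{q,p})=q$.
\end{itemize}
A clique through the new vertex is isomorphic to a clique of $e(\str C)$ or of $\str C$, respectively, so these are insertions. They have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $de^{[p]}=e^{[p+1]}d$ for $d\in E_p$. Indeed, the vertex added by $e^{[p]}$ is not open at $p$. So on both sides the two new vertices are nonadjacent, and they are attached to the old vertices in the same way.
\item $\delta^{q,p}$ and $e^{[p]}$ agree on all nodes $d_{p-1}\cdots d_{q+1}e^{[q]}(x)$ with $d_i\in E_i$. This is clear if $x$ has level below $q$. Otherwise the vertex $q$ has no neighbour in $[n,q)$, the vertices open at $p$ are those that were open at $q$ in $x$, and the letter at $q$ is a copy of the letter at $j(e)$.
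\end{enumerate}

For a word $x=x_0\dots x_{N-1}$ over the alphabet $E_n$, put $u(x)=x_{N-1}^{[m+N-1]}\cdots x_0^{[m]}$, and colour $x$ by $g_{u(x)}$. Theorem~\ref{thm:CS} gives a word $\xi=\xi_0\dots\xi_{N-1}$ and a colour $g$. Let $\xi_i$ be the first $\lambda$. For $j\ne i$ put $d_j=\delta^{m+i,m+j}$ if $\xi_j=\lambda$, and $d_j=\xi_j^{[m+j]}$ otherwise. Define
$$\ell=d_{N-1}\cdots d_{i+1}\,d_{i-1}\cdots d_0\,g.$$
Then $\ell|n=u(\xi_0\dots\xi_{i-1})g\in\cA$, so $\ell\in\cA$. For $e\in E_n$ we have $e=e^{[n]}$, so (a) gives $d_{i-1}\cdots d_0ge=e^{[m+i]}d_{i-1}\cdots d_0g$. Now (b) gives $\ell e=u(\xi(e))g\in\cA$.
\end{proof}

\begin{lemma}\label{lem:step}
If $\cA$ is large in $\cH_n$, there are $h,p\in\cH_n$ with $p=p|n$ and $hp\in\cA$ such that
$$\cA(h,p)=\{u\in\cH_{\tilde p(n)+1}:hupe\in\cA\text{ for all }e\in E_n\}$$
is large in $\cH_{\tilde p(n)+1}$.
\end{lemma}
\begin{proof}
By (H5), $\cA(h,p)$ is a union of $\equiv_{\tilde p(n)+1}$-classes. If the lemma fails, Lemma~\ref{lem:fusion} applies with $k=n$ to the statement ``$hp\notin\cA$ or $\cA(h,p)=\emptyset$''. So this statement holds for some $h$ and all $p$. Apply Lemma~\ref{lem:line} to $\{g\in\cH_n:hg\in\cA\}$, and use (H2) to write the resulting $\ell$ as $up$ with $p=\ell|n$. Then $hp\in\cA$ and $u\in\cA(h,p)$, a contradiction.
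\end{proof}

\begin{prop}\label{prop:pigeon}
Every finite colouring of $\cH_n$ that is constant on $\equiv_n$-classes is constant on $H\cH_n$ for some $H\in\cH_n$.
\end{prop}
\begin{proof}
It suffices to treat two colours, and we may assume that the first colour class $\cA$ is large. Let $G_i$ be the set of products $e_{n+i-1}\cdots e_n$ with $e_j\in E_j$. We construct $h_i,f_i\in\cH_n$ with $f_i=f_i|(n+i)$ such that, for $m_i=\tilde f_i(n+i)$, the set
$$\cA_i=\{u\in\cH_{m_i}:h_iuf_ig\in\cA\text{ for all }g\in G_i\}$$
is large in $\cH_{m_i}$. Start with $h_0=f_0=\mathrm{id}$. Apply Lemma~\ref{lem:step} to $\cA_i$ to get $h$ and $p$, and put $h_{i+1}=h_ih$ and $f_{i+1}=pf_i$. Then $m_{i+1}=\tilde p(m_i)+1$. For $u\in\cA_i(h,p)$, $e\in E_{n+i}$ and $g\in G_i$, (H4) gives $e'\in E_{m_i}$ with
$$h_{i+1}uf_{i+1}eg=h_i(hupe')f_ig\in\cA.$$
So $\cA_{i+1}\supseteq\cA_i(h,p)$ is large.

Put $H_i=h_{i+1}f_{i+1}$. Since $hp\in\cA_i$, we have $H_iG_i\subseteq\cA$. Also $H_{i+1}\in h_{i+1}\cH_{m_{i+1}}f_{i+1}$ and $\tilde f_{i+1}(n+i)<m_{i+1}$, so $H_{i+1}\equiv_{n+i}H_i$. Let $H$ be the limit. If $g\in\cH_n$ and $\tilde g(n)=n+i$, then $g|n\in G_i$ and $Hg\equiv_nH_i(g|n)\in\cA$.
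\end{proof}

\begin{theorem}\label{thm:ramsey}
Every finite colouring $\chi$ of $\cH$ that is constant on $\equiv_k$-classes is constant on $h\cH$ for some $h\in\cH$.
\end{theorem}
\begin{proof}
Level $0$ is never skipped, so the case $k=0$ is trivial. We pass from $k$ to $k+1$. Let $f=f|k$ and $m=\tilde f(k)+1=\tilde f(k+1)$. For every $h$, the colouring $u\mapsto\chi(huf)$ of $\cH_m$ is constant on $\equiv_m$-classes. By Proposition~\ref{prop:pigeon} and Lemma~\ref{lem:fusion}, some $h$ makes this colouring constant for every $f$. By (H2), $\chi(hg)$ then depends only on $g|k$, and the induction hypothesis applies.
\end{proof}

\section{Envelopes}\label{sec:env}
Let $\str G$ be an $\cS$-free partial $L$-structure on $\omega$ with finitely many ranks, and let letters $c(n,v)\in\Sigma$ be given for $n\le v$. We represent $\str G$ by nodes so that every $k$-element set is the image, under a substitution, of nodes of bounded level.

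For every rank $R$ occurring in $\str G$ fix $Y_R$ and $\bar u^R$ with $\rk_{\str G}(\bar u^R/Y_R)=R$. An \emph{$n$-pattern of length $j$}, where $0\le j\le n$, is the type $\tau$ over $[0,n]$ of a $j$-tuple $\bar v$ of distinct vertices of $\str G$ above $n$. It determines $R=\rk_{\str G}(\bar v/[0,n])$. Its \emph{block} $Y_\tau$ is a fresh copy of $\str G[Y_R]$.

We define a partial structure $\str J$ on $\omega$. Its first vertex is the \emph{root}, which is followed by \emph{stages} $0,1,\dots$. Stage $n$ consists of a \emph{marker}, then the blocks of all $n$-patterns in order of nondecreasing length, and finally a \emph{main vertex} $\hat n$. The faces are the following, and no others.
\begin{enumerate}[label=(J\arabic*)]
\item The map $v\mapsto\hat v$ embeds $\str G$.
\item The root and the markers are starred and lie in no tuple of an $L$-relation. The root is adjacent to all main vertices, and the marker of stage $n$ is adjacent to $\hat n$.
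\item Let $\tau,\bar v,R$ be as above. Let $f$ be an injective partial map, possibly empty, from $(n,\infty)$ to $[0,j)$ such that $b\mapsto v_{f(b)}$ preserves the type over $[0,n]$. Then $(\hat b)_{b\in\operatorname{dom}f}$ is attached to $Y_\tau$ as $(u^R_{f(b)})_{b\in\operatorname{dom}f}$ is attached to $Y_R$.
\end{enumerate}
For finite $B\subseteq(n,\infty)$, consider the test consisting of $\str G[B]$ and all maps $f$ in (J3) with domain inside $B$. It is passed by $\bar v$ over $[0,n]$, and hence by $\bar u^R$ over $Y_R$. So (J3) is consistent and creates no member of $\cS$ on $Y_\tau$ and the later main vertices. An unstarred clique consists of main vertices, or of part of one block and later main vertices. Hence $\str J$ is $\cS$-free.

\begin{lemma}\label{lem:host}
Let $\bar a$ be a tuple of distinct vertices of $\str G$ above $n$, and let $\hat a$ be the corresponding tuple of main vertices. Then $\rk_{\str G}(\bar a/[0,n])\subseteq\rk_{\str J}(\hat a/[0,\hat n])$. If $\bar a$ has $n$-pattern $\tau$, then $\rk_{\str J}(\hat a/Y_\tau)=\rk_{\str G}(\bar a/[0,n])$.
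\end{lemma}
\begin{proof}
Let $\str H$ witness that $\bar a$ passes $(\str B,\theta)$ over $[0,n]$. Attach to $\str H$ the root and the markers and blocks of stages $0,\dots,n$ by (J2) and (J3), with $B$ in the role of the vertices above $n$. The argument just given shows that the result is well defined and $\cS$-free. In it, the type of a tuple from $B$ over $[0,\hat n]$ is computed from its type over $[0,n]$ in the same way as in $\str J$. So it is a witness for $\hat a$ over $[0,\hat n]$. The second claim is immediate from (J3).
\end{proof}

Define $\iota(v)=(\str J[[0,\hat v]],w^v)\in\cN$, where $w^v_m=c(n,v)$ if $m$ lies in stage $n$. For this purpose the root belongs to stage $0$.

\begin{prop}\label{prop:env}
For every $k\ge1$ there is $N$ such that for every $k$-element set $A\subseteq\omega$ we have $\iota(A)=g(A_0)$ for some $g\in\cH$ and some set $A_0$ of nodes of level less than $N$.
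\end{prop}
\begin{proof}
Let $V_n$ be the increasing tuple of the vertices $\hat a$ with $a\in A$ and $a>n$. Call a block \emph{short} if its pattern has length at most $k$. Short blocks have bounded size, since $\str G$ has finitely many ranks. The \emph{profile} of a short block $Y_\tau$ of stage $n$ consists of $V_n$ and the ordered isomorphism type of $\str J[Y_\tau\cup V_n]$. We consider only stages up to $\max A$. The \emph{envelope} $I$ consists of:
\begin{enumerate}
\item the root and all stages $n<k$;
\item the marker and the main vertex of each stage $n\in A$;
\item the marker of each stage $n$ for which the function $c(n,\cdot)$ on $A\cap[n,\infty)$ differs from the corresponding functions of all earlier stages;
\item each short block whose profile differs from those of all earlier short blocks.
\end{enumerate}
The size of $I$ is bounded by a number $N$ independent of $A$.

For $a\in A$, let $x_m(a)$ be the node obtained from $\iota(a)$ by keeping only the positions in $[0,m)\cup I$. Then $x_0(a)$ has level less than $N$, and $x_m(a)=\iota(a)$ for $m\ge\max I$. If $m\in I$ then $x_{m+1}=x_m$. So it suffices to find, for each $m<\max I$ outside $I$, an insertion $e\in E_m$ with $e(x_m(a))=x_{m+1}(a)$ for all $a\in A$. Let $m$ lie in stage $n$. Then $n\ge k$.

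The letters at position $m$ are copies of the letters at one earlier position $j(e)$. If $m$ is not a marker, take the marker of stage $n$. If it is, use item~3.

For the frames, we first show that
\begin{equation}\label{eq:rank}
\rk_{\str J}(V_n/[0,m])=\rk_{\str J}(V_n/[0,m)).
\end{equation}
By Lemma~\ref{lem:rank}, it suffices to show that the right side is contained in $\rk_{\str J}(V_n/Y)$ for every clique $Y$ with maximum $m$.
\begin{itemize}
\item If $m$ is a marker, then $Y=\{m\}$. This vertex is starred and has no neighbour in $V_n$, so the rank over $Y$ is the rank over $\emptyset$.
\item If $m$ lies in a short block, then $Y$ lies in that block. An earlier block has the same profile, and so gives $V_n$ the same rank.
\item Otherwise the block of the $n$-pattern of $A\cap(n,\infty)$ precedes $m$. By Lemma~\ref{lem:host}, the rank over this block is contained in the rank over $[0,\hat n]\supseteq Y$.
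\end{itemize}
This proves~\eqref{eq:rank}.

Let $\rho$ send $\tp_{\str J}(T/m)$ to $\tp_{\str J}(T/m+1)$ for $T\subseteq V_n$. In tests we identify the entries of $V_n$ with their indices. If $T,T'\subseteq V_n$ have the same type over $m$, then the test consisting of $\str J[T]$ and the increasing bijections onto $T$ and $T'$ is passed over $[0,m)$. By~\eqref{eq:rank} it is passed over $[0,m]$, so $T$ and $T'$ have the same type over $m+1$. Thus $\rho$ is a rule.

Suppose that $\rho(\str C)$ contains a member of $\cS$ for some frame $\str C$, and let $B$ be as in Observation~\ref{obs:skel}. Then $\str C$ and $\str J$ agree on $[0,m)$. Let $\theta$ consist of all increasing partial maps from $B$ to $V_n$ that preserve the type over $m$. The test $(\str C[B],\theta)$ is passed over $[0,m)$, with witness $\str C[[0,m)\cup B]$. By~\eqref{eq:rank} it has a witness over $[0,m]$. By Observation~\ref{obs:skel} this witness contains the skeleton, a contradiction. So $\rho$ and $j(e)$ define an insertion $e$.

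It remains to check that $e$ turns $\str J[[0,m)\cup I]$ into $\str J[[0,m]\cup I]$. Each block is inside $I$ or disjoint from it, so all later neighbours of $m$ in $I$ belong to $V_n$. The last earlier neighbour of a main vertex is its marker. So the main vertices open at $m$ in $\str J[[0,m)\cup I]$ are exactly those of $V_n$. All other open vertices lie in blocks and are not adjacent to the root, so no set containing one has its type in the domain of $\rho$. Hence $e$ adds exactly the required faces.
\end{proof}

\section{Big Ramsey degrees}\label{sec:big}
\subsection{Upper bounds}
A \emph{system} on $\str G$ consists of an equivalence $\approx$ with finitely many classes on each $G^k$. We require that equivalent tuples have the same type, and that they remain equivalent when their coordinates are selected, permuted or repeated in the same way.

\begin{theorem}\label{thm:core}
Let $\cS$ be a family of skeleta and $\cW$ a regular language. There is an $\cS$-free and $\cW$-free partial structure $\str U$ with the following property. Every infinite $\cS$-free and $\cW$-free partial structure $\str G$ with finitely many ranks has a system such that, for every $k$ and every finite colouring $\chi$ of $U^k$, there is an embedding $\eta\colon\str G\to\str U$ with $\chi\circ\eta$ constant on each class.
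\end{theorem}
\begin{proof}
We may assume that $\cW$ omits the empty word and is closed under cyclic shifts, since the cyclic closure of a regular language is regular. Fix a deterministic finite automaton for $\cW$, and let $\Sigma$ be the power set of its set of states. For $S\in\Sigma$ and a step $a$, let $S\cdot a$ be the set of states reached from $S$ by reading $a$.

Nodes $(\str C,w)$ and $(\str C',w')$ of levels $n\le n'$ are \emph{linked} if $\str C$ is an initial part of $\str C'$, the set $\{n,n'\}$ is an unstarred face of $\str C'$, and
$$w_i\cdot\st(n,n')\subseteq w'_i\quad\text{and}\quad w'_i\cdot\st(n',n)\subseteq w_i\qquad\text{for all }i\le n.$$
The vertices of $\str U$ are the nodes that are linked to themselves and whose last letter contains the initial state and no accepting state. A face of $\str U$ is a set of pairwise linked vertices of distinct levels whose levels form a face of the longest frame. It carries the structure of that face.

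A clique of $\str U$ embeds into its longest frame, so $\str U$ is $\cS$-free. Given a closed walk in $\str U$, start it at a vertex $(\str C,w)$ of least level $n$. By induction, the state of the automaton at each vertex of the walk belongs to the letter of that vertex at position $n$. The final state lies in $w_n$ and so is not accepting. Thus $\str U$ is $\cW$-free.

Assume $G=\omega$. Let $c(n,v)$ be the set of states reached by reading walks from $n$ to $v$ in $\str G$, including the trivial walk if $n=v$. Take $\iota$ from Section~\ref{sec:env}. The last letter $c(v,v)$ of $\iota(v)$ contains the initial state and no accepting state, and $\iota(u),\iota(v)$ are linked whenever $\{u,v\}$ is a face. Insertions preserve last letters and, by (I2) and (I3), they preserve being linked. They also preserve the partial structure induced on old vertices. So $h\iota$ embeds $\str G$ into $\str U$ for every $h\in\cH$.

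Let $\sim$ be the equivalence on $\cN^k$ generated by the pairs $(\bar x,g(\bar x))$, $g\in\cH$. Put $\bar a\approx\bar b$ if $\bar a$ and $\bar b$ have the same type and $\iota(\bar a)\sim\iota(\bar b)$. By Proposition~\ref{prop:env} there is a finite $\Xi_0\subseteq\cN^k$ such that every $\iota(\bar a)$ is $g(\bar x)$ for some $g\in\cH$ and $\bar x\in\Xi_0$. So $\approx$ is a system. Choose a finite $\Xi\supseteq\Xi_0$ inside which any two equivalent members of $\Xi_0$ are joined by a chain of generating pairs.

Extend $\chi$ arbitrarily to $\cN^k$, and colour $g\in\cH$ by $(\chi(g(\bar x)))_{\bar x\in\Xi}$. This colour depends only on $g|N$, where $N$ bounds the levels in $\Xi$. Theorem~\ref{thm:ramsey} gives $h$ with $\chi(hg(\bar x))=\chi(h(\bar x))$ for all $g\in\cH$ and $\bar x\in\Xi$. Then $\eta=h\iota$ is as required.
\end{proof}

A system on a structure $\str M$ is \emph{canonical} if for every finite colouring $\chi$ of any $M^k$ there is $\eta\in\Emb(\str M,\str M)$ with $\chi\circ\eta$ constant on each class. The next lemma is a variant of arguments of Hubi\v cka and Zucker~\cite{HZ} and of Hu~\cite[Theorem~1.1]{Hu}.

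\begin{lemma}\label{lem:brs}
A structure $\str M$ with a canonical system admits a big Ramsey structure. In particular, it has finite big Ramsey degrees.
\end{lemma}
\begin{proof}
For a self-embedding $\eta$, put $\bar a\approx_\eta\bar b$ if $\eta(\bar a)\approx\eta(\bar b)$. This system is again canonical. We construct $\eta_0=\mathrm{id},\eta_1,\dots$ such that every $\approx_{\eta_k}$-class of $M^k$ meets every copy of $\str M$, and such that $\approx_{\eta_{k+1}}$ and $\approx_{\eta_k}$ agree on $M^k$.

Given $\eta_k$, choose $\zeta$ minimising the number of $\approx_{\eta_k\zeta}$-classes of $M^{k+1}$. By canonicity there is $\zeta'$ such that $\zeta\zeta'$ maps each $\approx_{\eta_k}$-class of $M^k$ into a class. The induced map on the finitely many classes is onto, because each class meets the image of $\zeta\zeta'$. So it is a bijection, and $\eta_{k+1}=\eta_k\zeta\zeta'$ has both properties.

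Expand $\str M$ by naming the $\approx_{\eta_k}$-classes of $M^k$ for all $k$. The class of a tuple determines those of its subtuples. So the pullbacks of the expansion to a finite substructure $\str A$ correspond to the classes in $\Emb(\str A,\str M)$. Each occurs in every copy of $\str M$, and by canonicity their number is the big Ramsey degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:rank}, Theorem~\ref{thm:core} applies to $\str G=\str M$. Let $\psi$ be a realisation of $\str U$ in $\str M$. Given a colouring $\chi$ of $M^k$, apply Theorem~\ref{thm:core} to $\chi\circ\psi$ to get $\eta$. Since $\str M$ is complete, $\psi\eta$ is a self-embedding of $\str M$. So the system is canonical, and Lemma~\ref{lem:brs} applies.
\end{proof}

\subsection{Infinite degrees}
Let $T,Z,X,X'$ be disjoint finite sets with $t=|T|\ge2$ and $Z,X\neq\emptyset$. Let $\str D$ on $T\cup Z\cup X$ and $\str D'$ on $T\cup Z\cup X'$ be structures that agree outside the star of $T$. Consider maps $v,z,x$ from $T,Z,X$ to a structure $\str M$. We say that $x$ \emph{blocks} $(z,v)$ if, for each $b\in T$, the map $v\cup z\cup x$ restricts to an embedding of $\str D-b$. We say that $(z,v)$ is \emph{marked} if $v\cup z$ extends to an embedding of $\str D'$.

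As in communication complexity, a \emph{cylinder intersection} in $[0,n)^T$ is a set $\bigcap_{b\in T}C_b$, where membership in $C_b$ does not depend on coordinate $b$. There are at most $2^{tn^{t-1}}$ of them. For $N\ge1$ put $I_N=[0,tN+1)$. By counting, some $R_N\subseteq I_N^T$ is not a union of $N$ cylinder intersections.

The structure $\str G(\str D,\str D')$ has the following vertices:
\begin{itemize}
\item a copy $Z_i$ of $Z$ for each $i\in\omega$;
\item for each $i$ and $N$, a copy $X_{i,N,c}$ of $X$ for every $c\in R_N$, and a copy $X'_{i,N,c}$ of $X'$ for every $c\in I_N^T\setminus R_N$;
\item a vertex $(b,\nu,\gamma)$ for each $b\in T$, each sequence $\nu=(N_0,\dots,N_\ell)$ and each $\gamma\in\prod_{i\le\ell}I_{N_i}$;
\item infinitely many \emph{spare} vertices, which are isolated copies of one fixed vertex of $Z$.
\end{itemize}
Given $\nu$ and points $c_i\in I_{N_i}^T$, the \emph{transversal} with coordinates $c_0,\dots,c_\ell$ is the map $v(b)=(b,\nu,(c_i(b))_{i\le\ell})$. For every transversal $v$ and every $i\le\ell$, place a copy of $\str D$ on $v(T)\cup Z_i\cup X_{i,N_i,c_i}$ if $c_i\in R_{N_i}$. Otherwise place a copy of $\str D'$ on $v(T)\cup Z_i\cup X'_{i,N_i,c_i}$. There are no other tuples. The intersection of two placed copies never properly contains a transversal. So they agree on it, and all placed copies are induced.

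\begin{prop}\label{prop:block}
If $\str G(\str D,\str D')$ embeds into $\str M$ and no marked pair in $\str M$ is blocked, then some substructure of $\str M$ with $t+3$ vertices has infinite big Ramsey degree.
\end{prop}
\begin{proof}
Assume $M=\omega$. Let $\kappa(z,v)$ be the least $n$ such that some $x\colon X\to[0,n]$ blocks $(z,v)$, or $\infty$ if there is none. Let $\str A$ consist of $\str D[T]$ and three spare vertices. For an embedding $(v,u_0,u_1,u_2)$ of $\str A$, put
$$g(n)=\max\bigl(\{n\}\cup\{\kappa(z,v): z\colon Z\to[0,n],\ \kappa(z,v)\le u_2\}\bigr).$$
Colour the embedding by the least $p$ with $g^p(u_0)\ge u_1$, or by $0$ if there is none. We show that every copy of $\str G(\str D,\str D')$ in $\str M$ has all positive colours. Reducing colours modulo an arbitrary integer then proves the proposition.

Fix such a copy, and let $z_i\colon Z\to Z_i$ be the natural maps. Choose spare vertices $\mu_0<\mu_1<\cdots$ with $Z_i\subseteq[0,\mu_i]$, and define recursively
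$$N_i=(\mu_{i+1}+1)^{|X|}\prod_{j<i}|I_{N_j}|^t.$$
Let $\beta_i$ be the largest vertex in the sets $X_{i,N_i,c}$. We claim that for every $\ell$ there is a transversal $v_\ell$ with
\begin{equation}\label{eq:delay}
\mu_{i+1}<\kappa(z_i,v_\ell)\le\beta_i\qquad\text{for all }i\le\ell.
\end{equation}
Take $\nu=(N_0,\dots,N_\ell)$ and choose the coordinates in the order $c_\ell,\dots,c_0$. Suppose that $c_{i+1},\dots,c_\ell$ have been chosen. For each $x\colon X\to[0,\mu_{i+1}]$ and each value of $(c_0,\dots,c_{i-1})$, consider the set of those $c_i$ for which $x$ blocks $(z_i,v)$, where $v$ is the resulting transversal. It is a cylinder intersection by the definition of blocking. It lies inside $R_{N_i}$, because the other points give marked pairs. There are $N_i$ such sets, so some $c_i\in R_{N_i}$ lies in none of them. This choice ensures~\eqref{eq:delay} for $i$.

Pass to a subsequence of the $v_\ell$ along which $\kappa(z,v_\ell)$ converges to some $\kappa_*(z)\in\omega\cup\{\infty\}$ for every $z$. Put
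$$g_*(n)=\max\bigl(\{n\}\cup\{\kappa_*(z):z\colon Z\to[0,n],\ \kappa_*(z)<\infty\}\bigr).$$
This function is nondecreasing and has finite values. By~\eqref{eq:delay}, $g_*(\mu_i)>\mu_{i+1}$. Let $s(i)$ be the least $p$ with $g_*^p(\mu_0)\ge\mu_i$. Then $s(0)=0$, $s(i+1)\le s(i)+1$, and $s$ is unbounded. So every $p\ge1$ equals $s(i)$ for some $i\ge1$.

Choose a spare vertex $u>g_*^p(\mu_0)$. For late terms $v_\ell$ of the subsequence, the function $g$ of the embedding $(v_\ell,\mu_0,\mu_i,u)$ agrees with $g_*$ at $\mu_0,g_*(\mu_0),\dots,g_*^{p-1}(\mu_0)$. This embedding has colour $p$.
\end{proof}

The second source of infinite degrees extends Sauer's argument~\cite{Sauer} from vertices to tuples.

\begin{prop}\label{prop:ages}
Let $\str M$ be the \Fraisse{} limit of a free amalgamation class. If $\str M$ has infinitely many ages of $k$-tuples, then it does not have finite big Ramsey degrees.
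\end{prop}
\begin{proof}
Given $Y$ and $\bar v$, choose pairwise disjoint tuples $\bar v^s$, one for each nonempty injective sequence $s$ in $[0,k)$, such that $\bar v^s$ has the type of $\bar v\circ s$ over $Y$. Let $\bar v^*$ be their concatenation; its length $k^*$ depends only on $k$. An \emph{ordered test} is a finite linearly ordered structure $\str B$ with a set of pairs $(T,s)$, where $T\subseteq B$ and $|T|$ is the length of $s$. It is passed by $\bar v^*$ over $Y$ if $\str B$ embeds into $\str M$ outside $Y$ so that, for each such pair, $T$ listed in the order of $\str B$ gets the type of $\bar v^s$ over $Y$. The set of passed ordered tests, the \emph{ordered age} of $\bar v^*$, determines the age of $\bar v$. So there are infinitely many ordered ages.

Assume $M=\omega$, and colour a pair $(\bar w,u)$, where $\bar w$ is an injective $k^*$-tuple above $u$, by the ordered age of $\bar w$ over $[0,u]$. We show that every copy $\str M'$ of $\str M$ has all the ordered ages found above. By merging colours we then get finite colourings of $(k^*+1)$-tuples with arbitrarily many colours in every copy. These tuples have finitely many isomorphism types, so one type has infinite degree.

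Realise a given ordered age by $Y$ and $\bar v^*$ inside $\str M'$, and pick $u\in M'$ above $Y$. The finite extensions of $Y$ form a free amalgamation class, once relations with parameters from $Y$ are named. All of them embed over $Y$ into $\str M'$ with their new vertices above $u$. Colour tuples by their types over $[0,u]$ and apply Theorem~\ref{thm:NR} repeatedly. It follows that every finite linearly ordered $B\subseteq M\setminus Y$ has a copy over $Y$, in $\str M'$ and above $u$, in which the type over $[0,u]$ of each $B$-increasing tuple of length at most $k$ is a function $\varphi$ of its type over $Y$. There are finitely many such functions, so by joint embedding one $\varphi$ works for all $B$.

Let $\bar w$ be such a copy of $\bar v^*$, ordered by its coordinates. By the choice of $\varphi$, every ordered test passed by $\bar v^*$ over $Y$ is passed by $\bar w$ over $[0,u]$. The converse is clear, so $(\bar w,u)$ has the given colour.
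\end{proof}

\subsection{Free amalgamation classes}
\begin{lemma}\label{lem:default}
Let $\K$ be a free amalgamation class with the link extension property and with \Fraisse{} limit $\str M$. A partial structure is realisable in $\str M$ if all skeleta that it contains are. If $\K$ is defined by forbidden substructures with at most $q$ vertices, where $q\ge r$, it suffices to consider skeleta with at most $q$ vertices.
\end{lemma}
\begin{proof}
Let $2\le|Q|\le r$, and let $\partial$ be a partial structure whose faces are the nonempty proper subsets of $Q$. A \emph{filling} of $\partial$ is a member of $\K$ on $Q$ extending $\partial$. A filling $\Lambda$ is a \emph{default} if every $\str D\in\K$ that induces a filling of $\partial$ on $Q$ can be turned into a member of $\K$ inducing $\Lambda$ by changing only tuples that contain $Q$.

We claim that if $\partial$ has a filling $\Lambda_0$, then it has a default. Otherwise every filling $\Lambda$ has a counterexample $\str D_\Lambda$, and we may assume that these pairwise intersect in $Q$. Write $Q=T\cup\{y\}$ with $y\notin T$. By the link extension property, applied one vertex at a time, $\Lambda_0$ extends to some $\str D^0_\Lambda\in\K$ on $D_\Lambda$ that agrees with $\str D_\Lambda$ outside the star of $T$. Let $\str D$ be the free amalgam of the $\str D_\Lambda^0$ over $Q$, and let $\str D'$ be the free amalgam of the $\str D_\Lambda-y$ over $T$. These agree outside the star of $T$, so we obtain $\str D''\in\K$. A tuple not containing $Q$ omits $y$ or a vertex of $T$. Hence $\str D''$ agrees with every $\str D_\Lambda$ on such tuples. For $\Lambda=\str D''[Q]$ this contradicts the choice of $\str D_\Lambda$.

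Fix a default for every linearly ordered isomorphism type of $\partial$ that has a filling. Given a linearly ordered partial structure $\str C$, fill its non-faces of sizes $2,3,\dots,r$ in turn with the defaults. Call the result $\overline{\str C}$, if it is defined. This operation commutes with taking induced parts. If $\str C$ is finite and realisable, then $\overline{\str C}$ is defined and lies in $\K$. Indeed, start from any completion in $\K$ and change the non-faces to their defaults in order of size; no change affects a face or a set treated earlier. It follows that $\str C$ is realisable if all its finite induced parts are. Under the assumption on $q$, parts with at most $q$ vertices suffice.

It remains to show that a finite non-realisable $\str C$ is a skeleton if deleting any vertex or any maximal face makes it realisable. Let $s$ be the largest size of a face. If $s=1$, then $\str C$ is a single vertex, as $\K$ is closed under disjoint unions. Suppose that $s\ge2$ and $\str C$ is not an $s$-skeleton. Exchanging one vertex at a time, we find a face $T\cup\{a\}$ and a non-face $T\cup\{y\}$, both of size $s$. Let $\str C^-$ be $\str C$ without the face $T\cup\{a\}$. Then $\str D=\overline{\str C^-}$ and $\str D'=\overline{\str C-y}$ lie in $\K$, and on their common vertices they differ only in tuples containing $T\cup\{a\}$. Let $\str D''$ be given by the link extension property. It agrees with $\str D'$ on the faces of $\str C$ omitting $y$. It agrees with $\str D$ on the faces containing $y$, since these do not contain $T$. So $\str D''$ completes $\str C$, a contradiction.
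\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Assume (iii), and let $\cS$ consist of the skeleta not realisable in $\str M$. By Lemma~\ref{lem:default}, the realisable partial structures are exactly the $\cS$-free ones. By Observation~\ref{obs:age}, $\str M$ has finitely many ranks. The proof of Theorem~\ref{thm:main}, with $\cW=\emptyset$, now gives (ii). If $\K$ is defined by finitely many forbidden substructures and has the link extension property, then Lemma~\ref{lem:default} provides a finite $\cS$, and Theorem~\ref{thm:main} gives (ii) directly. Clearly (ii) implies (i).

Assume (i). Proposition~\ref{prop:ages} gives the condition on ages. Suppose that the link extension property fails for $\str D,\str D',T,y$. Then $|T|\ge2$, since for $T=\{b\}$ the free amalgam of $\str D'$ and $\str D-b$ would serve as $\str D''$. Put $X=\{y\}$, $X'=\emptyset$ and $Z=D\setminus(T\cup\{y\})$. The set $Z$ is nonempty, as $\str D'\ne\str D-y$. A marked and blocked pair in $\str M$ would induce a structure $\str D''$, so there is none.

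Consider a set of vertices of $\str G(\str D,\str D')$ any two of which lie in a common tuple, other than a single spare vertex. Its vertices $(b,\nu,\gamma)$ have distinct $b$ and the same $\nu$. Its other vertices lie in one $Z_i$ and at most one $X_{i,N,c}$. If it meets $X_{i,N,c}$, then $N_i=N$ and $\gamma_i=c(b)$ for all its vertices $(b,\nu,\gamma)$. So the set lies in a placed copy of $\str D$ or $\str D'$. Membership in a free amalgamation class is decided on such sets. Hence $\str G(\str D,\str D')$ embeds into $\str M$, and Proposition~\ref{prop:block} contradicts (i).
\end{proof}

\subsection{Forbidden homomorphisms}
\begin{lemma}\label{lem:wild}
A finite connected complex that is not tame has disjoint sets $T,\{a\},X,X'$ with the following properties. We have $|T|\ge2$, the set $X$ is connected, every vertex of $T\cup\{a\}$ has a neighbour in $X$, and $T\cup\{x\}$ is a non-face for all $x\in X$. Moreover, either
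\begin{enumerate}[label=\textup{(\alph*)}]
\item $X'=\emptyset$ and $T\cup\{a\}$ is a face, or
\item $X'$ is connected, it has no neighbour in $X$, and every vertex of $T\cup\{a\}$ has a neighbour in $X'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Pass to a minimal connected induced subcomplex that is not tame. No face separates it. If some clique does not induce a skeleton, it has a face $T\cup\{a\}$ of maximum size, which is at least $3$, and a non-face $T\cup\{x\}$ of the same size. This gives (a) with $X=\{x\}$. So assume that all cliques induce skeleta. Then the graph is not complete.

Suppose that there is an induced cycle of length at least $4$. It is not the whole complex. Take a component of its complement. The neighbours of this component on the cycle do not form a face, so two of them, $p$ and $p'$, are nonadjacent. A minimal set separating $p$ from $p'$ contains a vertex $a$ of the component and an interior vertex of each of the two arcs. These two interior vertices are nonadjacent; let them form $T$. After removing the separator, let $X$ and $X'$ be the components of $p$ and $p'$. Minimality of the separator gives (b).

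Otherwise the graph is chordal. Two maximal cliques adjacent in a clique tree~\cite{Gavril} meet in a set $Q$ that separates a vertex $x$ of the first from a vertex $x'$ of the second. The set $Q$ is not a face, so $Q\cup\{x\}$ induces an $s$-skeleton with $2\le s<|Q|$. For any $a\in Q$ we get (b) with $T=Q\setminus\{a\}$, $X=\{x\}$ and $X'=\{x'\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Suppose first that all the complexes are tame. We expand the language by rooted substructures, as is usual for these classes (see~\cite{HN}). For every $\str F\in\cF$, every substructure $\str Q$ of $\str F$ and every enumeration $\bar p$ of a face of $\str F$ inside $Q$, add a symbol $R_{\str Q,\bar p}$. For $\str A\in\Forb(\cF)$, let $\str A^+$ be the following partial structure on the complex of $\str A$. Its faces carry the relations of $\str A$, and $R_{\str Q,\bar p}(\bar a)$ holds if some homomorphism $\str Q\to\str A$ sends $\bar p$ to $\bar a$.

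Let $q\ge r$ bound the sizes of the members of $\cF$. Let $\cS$ consist of the skeleta with at most $q$ vertices that are contained in no $\str A^+$. Let $\cW$ consist of the words of length at most $q$ that are not words of closed walks in any $\str A^+$. Take $\str U$ from Theorem~\ref{thm:core}, and let $\str U^-$ be the structure formed by the $L$-tuples in its faces.

We claim that $\str U^-\in\Forb(\cF)$. Suppose that $f\colon\str F\to\str U^-$ is a homomorphism with $\str F\in\cF$. By tameness, $\str F$ has a rooted tree decomposition whose bags induce skeleta or cycles, with adjacent bags meeting in a face. The image of a bag $B$ is a skeleton or a closed walk in $\str U$. So there are $\str A_B\in\Forb(\cF)$ and $f_B\colon B\to A_B$ such that $f_B$ and $f$ map each face of $B$ to faces of $\str A_B^+$ and $\str U$ of the same type. Let $\str F_B$ be induced on $B$ and its descendants, and let $\bar p_B$ enumerate the face that $B$ shares with its parent.

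We show from the leaves up that $f_B$ extends to a homomorphism $\str F_B\to\str A_B$. For each child $B'$, the relation $R_{\str F_{B'},\bar p_{B'}}$ holds at $f_{B'}(\bar p_{B'})$ by induction. It therefore holds at $f(\bar p_{B'})$ and at $f_B(\bar p_{B'})$. The resulting homomorphisms $\str F_{B'}\to\str A_B$ combine with $f_B$. At the root we get a homomorphism $\str F\to\str A_B$, a contradiction.

So $\str U^-$ embeds into $\str M$. Every embedding $\str M^+\to\str U$ is an embedding $\str M\to\str U^-$. Hence Theorem~\ref{thm:core}, applied to $\str G=\str M^+$, gives a canonical system on $\str M$, and Lemma~\ref{lem:brs} applies.

Now suppose that the complex of some $\str F\in\cF$ is not tame. Take $T,a,X,X'$ from Lemma~\ref{lem:wild}, and put $Z=F\setminus(T\cup X\cup X')$ and $\str D'=\str F-X$. In case (a), let $\str D$ be $\str F$ without the tuples that contain $T\cup\{a\}$. In case (b), let $\str D=\str F-X'$. Every tuple of $\str F$ lies in $\str D'$ or in some $\str D-b$ with $b\in T$. So a marked and blocked pair would give a homomorphism $\str F\to\str M$. By Proposition~\ref{prop:block}, it remains to show that $\str G=\str G(\str D,\str D')$ is in $\Forb(\cF)$.

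The natural projection $\pi\colon\str G\to\str F$ is a homomorphism. Suppose that a member of $\cF$ maps to $\str G$. Since $\cF$ is reduced, this member is $\str F$, and we may assume that the homomorphism $\sigma$ satisfies $\pi\sigma=\mathrm{id}$. The connected set $X$ is mapped to a single copy $X_{i,N,c}$, so $c\in R_N$. Consequently $\sigma(a)\in Z_i$, and each $\sigma(b)$ with $b\in T$ is a vertex $(b,\nu,\gamma)$ with $N_i=N$ and $\gamma_i=c(b)$. In case (a), a tuple containing $T\cup\{a\}$ is then mapped into a placed copy of $\str D$, which has no such tuple. In case (b), the same reasoning shows that $X'$ is mapped to a copy with the same indices $i,N,c$. This is impossible as $c\in R_N$.

For graphs or uniform hypergraphs, let $\str A$ range over these only. Then $\str U^-$ and $\str G$ are of the same kind, and the proof is unchanged.
\end{proof}

\section{Applications}\label{sec:app}
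\subsection{Partial orders}
Let $r=2$ and $\cS=\emptyset$. The steps occurring in $\str P$ are $=$, $<$, $>$ and incomparability $\perp$. Let $\cW$ contain every word that uses any other step. Let it also contain every word over $\{=,<,\perp\}$ that has at most one $\perp$ and at least one letter different from $=$. This language is regular, and $\str P$ is $\cW$-free. In a $\cW$-free partial structure, the transitive closure of $<$ is a strict order which keeps all $\perp$-pairs incomparable. So Theorem~\ref{thm:main} applies, and we recover the main theorem of~\cite{Hub}.

\subsection{Hypergraphs and graphs}
\begin{proof}[Proof of Corollary~\ref{cor:hyper}]
If $\str F$ is complete, it is an $r$-skeleton. A partial structure whose faces are hypergraphs and which does not contain $\str F$ is completed by declaring all non-faces to be non-edges. So Theorem~\ref{thm:main} applies.

If $\str F$ is not complete, we show that the link extension property fails. There are an edge $T\cup\{a\}$ and a non-edge $T\cup\{y\}$, both of size $r$. When all copies are forbidden, let $\str D$ be $\str F$ without this edge and let $\str D'=\str F-y$. Any $\str D''$ contains $\str F$. When only induced copies are forbidden, both adding an edge to $\str F$ and deleting one give members of the class. So neither an edge nor a non-edge is a default, contrary to the proof of Lemma~\ref{lem:default}.
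\end{proof}

Aranda et al.~\cite{Types} asked about the class of structures with no injective homomorphism from the structure $\str F$ with binary tuples $(1,0),(1,2),(1,3)$ and ternary tuple $(0,2,3)$. The link extension property fails for $T=\{2,3\}$ and $y=1$, with $\str D$ the binary part of $\str F$ and $\str D'=\str F-1$. So this class does not have finite big Ramsey degrees, as they conjectured.

Infinite degrees also occur for graphs. The Petersen graph is a core, it is neither a clique nor a cycle, and no vertex or edge separates it. By Theorem~\ref{thm:hom}, the universal graph receiving no homomorphism from it does not have finite big Ramsey degrees.

\subsection{Infinitely many constraints}
Theorem~\ref{thm:free} also gives finite degrees for some classes that need infinitely many forbidden substructures. For a prime $p\equiv1\pmod4$, let $\str F_p$ be the complete graph on $\mathbb Z_p$ in which consecutive residues are joined in green, and the other pairs are red or blue according to the quadratic character of their difference. The green cycles prevent embeddings between different $\str F_p$. Let $\K$ be the class of graphs with red, blue and green edges that contain no $\str F_p$. It is a binary free amalgamation class, so it has the link extension property.

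By Weil's estimate (see~\cite{BT}), for fixed $j$ any $j$ vertices divide the remaining ones by quadratic characters into $2^j$ classes of size $p/2^j+O(\sqrt p)$. Fix $k$, and partition $\mathbb Z_p$ into $Y$ and $B$ so that the vertices of $B$ have at most $k$ types over $Y$. If $|B|>2k$, then three of them have the same type, and so $|Y|\le p/4+O(\sqrt p)$. If $2^{|Y|}\ge4k$, then $|B|\le p/4+O(\sqrt p)$. For large $p$ these bounds cannot both hold. Hence $\min(|Y|,|B|)\le c$ for some $c=c(k)\ge2$.

Let $\cS$ consist of the $\str F_p$ and the structures on at most two vertices outside $\K$. By the proof of Lemma~\ref{lem:rank}, a $k$-test that fails over a set either fails over a subset with at most $c$ vertices, or has a restriction to at most $c$ vertices that fails. So there are finitely many ranks. By Observation~\ref{obs:age} and Theorem~\ref{thm:free}, the \Fraisse{} limit of $\K$ admits a big Ramsey structure.

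\subsection{Free superpositions}
Suppose that two homogeneous structures with strong amalgamation, in disjoint languages, satisfy the hypothesis of Theorem~\ref{thm:main}. A partial structure is realisable in their free superposition exactly when both its reducts are realisable. So the superposition satisfies the hypothesis too. For example, any finite free superposition of copies of $\str P$, Henson's clique-free graphs and generic clique-free hypergraphs admits a big Ramsey structure.

\section{Concluding remarks}\label{sec:concl}
\subsection{Optimality}
Within the classes that they cover, Theorems~\ref{thm:free} and~\ref{thm:hom} determine exactly when all degrees are finite. The bounds from Proposition~\ref{prop:env} are crude, however, and Lemma~\ref{lem:brs} does not describe the expansion it produces. An explicit description in the style of~\cite{Exact,Poset} remains to be found, already for the tetrahedron-free hypergraph.

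\subsection{Other amalgamation classes}
We do not know whether every homogeneous structure in a finite binary language that is defined by finitely many forbidden substructures and has finite small Ramsey degrees also has finite big Ramsey degrees. Theorem~\ref{thm:main} requires the obstacles to be skeleta and cycles, and Proposition~\ref{prop:block} relies on a relation among at least three vertices, so neither decides this question.

\end{document}
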